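\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inter}[1]{{#1}^\circ}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Fixed points without compactness]{Fixed points of Thompson and Hilbert metric nonexpansive maps without compactness}
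\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on the interior of a normal, closed cone in a reflexive Banach space, every Thompson metric nonexpansive map with a bounded orbit has a fixed point. No compactness, weak continuity, monotonicity, or strict convexity is assumed. The same is true for Hilbert's projective metric, and for the Kobayashi distance on a bounded convex domain. This extends the recent solution of the fixed point problem for reflexive spaces from norms to these three geometries. It follows that an order-preserving homogeneous map on such a cone has an interior eigenvector exactly when its orbits are bounded in Hilbert's metric. We also show that nonempty fixed point sets of Thompson metric nonexpansive maps are nonexpansive retracts, and that for real analytic maps they are either singletons or unbounded. Every nonreflexive space has a closed subspace in which the existence theorems for cones fail.
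\end{abstract}

\maketitle

\section{Introduction}

Suppose that $C$ is a normal, closed cone in a real Banach space $X$, and that its interior $\inter{C}$ is not empty. Order-preserving subhomogeneous maps of $\inter{C}$ are nonexpansive in Thompson's metric $d_T$, and order-preserving homogeneous maps are also nonexpansive in Hilbert's projective metric $d_H$. Existence questions in nonlinear Perron-Frobenius theory are therefore fixed point questions for nonexpansive maps of these two geometries \cite{LemmensNussbaum,Nussbaum88}. A nonexpansive map with a fixed point has bounded orbits, and the basic problem is to decide when the converse holds.

Strict contractions were treated by Birkhoff \cite{Birkhoff57} and Thompson \cite{Thompson63}. For nonexpansive maps the converse is known in finite dimensions \cite{GaGu04,LemmensNussbaum,Nussbaum88}. In infinite dimensions the general theory has relied on compact or condensing maps \cite{LLNW18,Nussbaum88}, or on points with $f(x) \le x$ or $f(x) \ge x$ from which a monotone iteration can start. Lins \cite{Lins23} uses both tools. He shows that the Krasnoselskii iterates of a condensing $d_T$-nonexpansive map converge when there is a fixed point, and that the fixed point set is then a nonexpansive retract. For order-preserving maps he determines when that set is nonempty and bounded. For real analytic maps he proves that a nonempty bounded fixed point set is a single point, but without monotonicity this requires finite dimension.

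For maps that are nonexpansive in a norm, it has been known since 1965 that compactness can be traded for reflexivity together with a geometric condition such as normal structure \cite{Kirk65}. Whether reflexivity alone is enough was a central open problem of metric fixed point theory (see \cite{GoKi90}). An affirmative solution was announced by OpenAI \cite{OpenAI26} in September 2026. That theorem does not cover $d_T$ or $d_H$. These metrics are not translation invariant, their distance functions are not convex, and their nonexpansive maps need not be nonexpansive in any norm.

In Section \ref{sec:Existence} we prove that reflexivity alone is enough for these metrics too. Theorem \ref{thm:main} applies to a class of Finsler metrics on convex domains, and Corollary \ref{cor:orbits} concludes that a nonexpansive map with a bounded orbit has a fixed point. The class contains Thompson's metric, Hilbert's metric, and the Kobayashi distance. For the last of these, the conclusion was known for holomorphic maps \cite{MaVi91}, and for nonexpansive maps under further convexity or compactness hypotheses (see \cite{KRS01}). To our knowledge, the result for general cones and domains is new even when $X$ is a Hilbert space.

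Norms belong to the class as well, so Theorem \ref{thm:main} contains the theorem of \cite{OpenAI26}. Our proof does not use that paper, of which we have seen only the main statement. We claim no priority for the normed case or for the parts of our argument that would suffice for it. The additional difficulty in the other geometries is that an estimate which is exact for norms loses a constant factor, and the estimate has to be used infinitely many times. We explain this after the statement of Corollary \ref{cor:orbits}.

In Section \ref{sec:Sets} we remove, in reflexive spaces, the condensing assumption from \cite[Corollary 3.2]{Lins23} and the assumption of finite dimension from \cite[Theorem 5.2]{Lins23}. Section \ref{sec:Eigen} gives a nonlinear Perron-Frobenius theorem with no compactness hypothesis, and shows in Theorem \ref{thm:converse} that our existence results characterize reflexivity.

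\section{Preliminaries} \label{sec:Prelim}

The fixed point set of a map $f$ is written $\Fix(f)$. For a metric $d$, we write $B_r(x)$ for the \emph{closed} ball of radius $r$ about $x$. A map is \emph{$d$-nonexpansive} if $d(f(x),f(y)) \le d(x,y)$ for all $x,y$ in its domain.

\subsection{Thompson's and Hilbert's metrics}

A closed cone $C \subset X$ is always convex and satisfies $C \cap (-C) = \{0\}$. We write $x \le y$ for $y - x \in C$. The cone is \emph{normal} if $0 \le x \le y$ implies $\|x\| \le k\|y\|$ for a fixed constant $k$. For $\xi \in X$ and $x \in \inter{C}$, put
$$M(\xi/x) = \inf\{\beta \in \R : \xi \le \beta x\}, \qquad m(\xi/x) = \sup\{\beta \in \R : \beta x \le \xi\}.$$
Then for $x, y \in \inter{C}$,
$$d_T(x,y) = \log \max\{M(x/y), M(y/x)\}, \qquad d_H(x,y) = \log \frac{M(x/y)}{m(x/y)}.$$
The function $d_H$ depends only on the rays through $x$ and $y$. It is a metric on each \emph{section} $\Sigma = \{x \in \inter{C} : \psi(x) = 1\}$, where $\psi \in X^*$ is nonzero and nonnegative on $C$. After a translation, $\Sigma$ is an open convex subset of the Banach space $\ker \psi$. The Hilbert geometry of any bounded convex domain arises in this way.

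\subsection{Admissible metrics}

Let $\Omega$ be a nonempty open convex subset of $X$. Suppose that each $x \in \Omega$ is assigned a norm $\|\cdot\|_x$ on $X$, with $\|\xi\|_x$ continuous in $(x,\xi)$. Let $d(x,y)$ be the infimum of the lengths $\int \|\gamma'\|_\gamma$ of the piecewise $C^1$ paths $\gamma$ from $x$ to $y$ in $\Omega$. We call $d$ \emph{admissible} if it has the following properties.
\begin{itemize}
\item[A1.] For each $d$-bounded set $B$ there is $\ell \ge 1$ such that, for all $x \in B$, we have $\ell^{-1}\|\cdot\| \le \|\cdot\|_x \le \ell\|\cdot\|$, and $x + \xi \in \Omega$ whenever $\|\xi\| \le 1/\ell$.
\item[A2.] $t\|\xi\|_{tx + (1-t)a} \le \|\xi\|_x$ for all $x, a \in \Omega$, $\xi \in X$, and $0 < t \le 1$.
\item[A3.] For all $x,y \in \Omega$ and $h > 0$ there is $x' \in \Omega$ with $d(x',x) = h$ and $d(x',y) = d(x,y) + h$.
\item[A4.] There is a continuous function $\alpha: \Omega \times \Omega \to (0,\infty)$, with $\log \alpha$ bounded on products of $d$-bounded sets, such that
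$$d\left( \sum_{i=1}^n s_i x_i, \ \frac{\sum_{i} s_i \alpha(x_i,y_i) y_i}{\sum_{i} s_i \alpha(x_i,y_i)} \right) \le \max_i d(x_i,y_i)$$
for all $x_i, y_i \in \Omega$ and $s_i > 0$ with $\sum_i s_i = 1$. The inequality is strict unless all the numbers $d(x_i,y_i)$ are equal.
\end{itemize}
Taking all $y_i$ equal in (A4) shows that balls are convex.

\begin{proposition} \label{prop:examples}
The following metrics are admissible.
\begin{enumerate}[(a)]
\item The norm metric on $X$.
\item Thompson's metric on the interior of a normal, closed cone.
\item Hilbert's metric on a section $\Sigma$ of such an interior.
\item The Kobayashi distance on a bounded convex domain in a complex reflexive Banach space.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is clear with $\alpha = 1$. Nussbaum \cite{Nussbaum94} showed that $d_T$ and $d_H$ are the length metrics of
$$\|\xi\|_x^T = \max\{M(\xi/x), -m(\xi/x)\} \quad \text{and} \quad \|\xi\|_x^H = M(\xi/x) - m(\xi/x).$$

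(b) Fix $u \in \inter{C}$. By normality, $\|\cdot\|_u^T$ is equivalent to $\|\cdot\|$. If $d_T(x,u) \le r$, then $\|\cdot\|^T_x$ and $\|\cdot\|^T_u$ agree within a factor $e^r$. Also $x + \xi \in \inter{C}$ when $\|\xi\|^T_x < 1$. This gives (A1). Property (A2) holds because $tx \le tx + (1-t)a$. In (A3) one of the points $e^{\pm h}x$ will do. For (A4) take $\alpha = 1$, and let $d_i = d_T(x_i,y_i)$ and $r = \max_i d_i$. Then
$$\sum s_i x_i \le \sum s_i e^{d_i} y_i \le e^r \sum s_i y_i,$$
and the last two terms differ by an interior point of $C$ if some $d_i < r$. The same holds with $x_i$ and $y_i$ exchanged.

(c) For $\xi \in \ker \psi$ we have $m(\xi/x) \le 0 \le M(\xi/x)$, so $\|\xi\|^T_x \le \|\xi\|^H_x \le 2\|\xi\|^T_x$. Likewise $d_T \le d_H \le 2d_T$ on $\Sigma$. Now (A1) and (A2) follow as in (b). Hilbert's metric is additive along straight lines, and by (A1) it is unbounded along every maximal ray in $\Sigma$. This gives (A3). For (A4), take $\alpha(x,y) = m(x/y)$, which lies in $[e^{-d_H(x,y)},1]$, and sum the inequalities
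$$\alpha(x_i,y_i) y_i \le x_i \le e^{d_H(x_i,y_i)} \alpha(x_i,y_i) y_i$$
with weights $s_i$. Strictness follows as in (b).

(d) We use the following standard facts about such a domain \cite{DTV85,FrVe80,KRS01}. Its Kobayashi distance is the length metric of the Kobayashi-Royden norms. Holomorphic maps do not increase these norms. A set is $d$-bounded exactly when it has positive norm distance from the boundary. Any two points lie on a complex geodesic, that is, on an isometric holomorphic image of the Poincar\'e disc.

Comparison with norm balls gives (A1). The holomorphic maps $x \mapsto tx + (1-t)a$ give (A2), and complex geodesics give (A3). Let $r = \max_i d(x_i,y_i)$. By rescaling complex geodesics we get holomorphic discs that take the values $x_i$ at $0$ and $y_i$ at $\tanh r$. Their weighted average proves the inequality in (A4) with $\alpha = 1$. Suppose that $d(x_1,y_1) < r$. By (A3) we can increase the distance from $\sum s_i x_i$ to $\sum s_i y_i$ by an arbitrarily small change in $x_1$. The new distance is still at most $r$, so the original inequality was strict.
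\end{proof}

Parts (c) and (d) of the next lemma say that convex combinations of nearby points behave almost as they do for a norm.

\begin{lemma} \label{lem:estimates}
Let $d$ be admissible and let $B$ be a ball. There is $L \ge 1$ such that the following hold for all $u,u',v,v',y \in B$ and $0 \le s \le 1$.
\begin{enumerate}[(a)]
\item $L^{-1}\|u-v\| \le d(u,v) \le L\|u-v\|$ and $L^{-1} \le \alpha(u,v) \le L$. If $\|\xi\| \le 1/L$, then $u + \xi \in \Omega$ and $d(u,u+\xi) \le L\|\xi\|$.
\item $d(su + (1-s)v, su + (1-s)v') \le (1 - s/L)\, d(v,v')$.
\item If $\{u,u',v,v'\}$ has $d$-diameter at most $\rho$, then
$$d(su + (1-s)v, su' + (1-s)v') \le s(1+L\rho)\, d(u,u') + (1-s)(1+Ls\rho)\, d(v,v').$$
\item If $r \ge \max\{d(u,y), d(v,y)\}$, then
$$r - d(su + (1-s)v, y) \ge s e^{-L d(u,v)} (r - d(u,y)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion remains true when $L$ is increased. Write $B = B_R(o)$, let $B' = B_{5R+2}(o)$, and let $\ell$ be the constant in (A1) for $B'$. Distances between points of $B$ can be computed with paths whose length is at most twice the distance, and these lie in $B'$. If $z \in B'$ and $x \in \Omega$, then by (A1) we can write $z = tx + (1-t)a$ with $a \in \Omega$ and $t^{-1} = 1 + \ell\|z-x\|$. So (A2) gives
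\begin{equation} \label{compare}
\|\xi\|_z \le (1 + \ell\|z - x\|)\, \|\xi\|_x.
\end{equation}

(a) The first two statements follow from (A1), (A4), and the convexity of $B$. If $\|\xi\| \le 1/(2\ell)$, then each point $z$ of the segment from $u$ to $u+\xi$ is the midpoint of $u$ and a point of $\Omega$. Thus $\|\xi\|_z \le 2\|\xi\|_u$, and $d(u,u+\xi) \le 2\ell\|\xi\|$. In particular $u + \xi \in B'$.

(b) By (a), every ball is norm bounded. So there is $0<\theta<1$ such that, for all $u \in B$ and $x \in B'$, we have $u = \theta x + (1-\theta)a$ for some $a \in \Omega$. Then $z = su + (1-s)x$ equals $(1-s+s\theta)x + s(1-\theta)a$, and by (A2)
$$(1-s)\|\xi\|_z \le \frac{1-s}{1-s+s\theta}\|\xi\|_x \le (1 - s\theta)\|\xi\|_x.$$
Now integrate along paths from $v$ to $v'$.

(c) Take paths $\gamma_1$ from $u$ to $u'$ and $\gamma_2$ from $v$ to $v'$, of nearly minimal length and of length at most $2\rho$. Then $\|\gamma_1 - \gamma_2\| \le 5\ell\rho$ at all times. So $s\gamma_1 + (1-s)\gamma_2$ is within $5\ell\rho$ of $\gamma_1$ and within $5\ell s\rho$ of $\gamma_2$ in norm. Estimating its length by \eqref{compare} proves (c) for $L \ge 5\ell^2$.

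(d) If $s = 0$ or $d(v,y) \le d(u,y)$, this follows from the convexity of balls. Otherwise it is enough to treat $r = d(v,y)$, because the left side grows at least as fast in $r$ as the right side. Put
$$\rho = d(u,v), \qquad \mu = r - d(u,y) \in (0,\rho], \qquad z = su + (1-s)v, \qquad h = se^{-L\rho}\mu.$$
By (A3) there is $z'$ with $d(z',z) = h$ and $d(z',y) = d(z,y) + h$. Let $\gamma$ be a path from $z$ to $z'$ of length at most $(1+\eta)h$, where $0<\eta \le 1$. The path $\tilde\gamma = u + (\gamma - z)/s$ satisfies
$$\|\tilde\gamma - u\| \le 2\ell\rho e^{-L\rho} \le 2\ell/L \quad \text{and} \quad \|\tilde\gamma - \gamma\| \le 3\ell\rho.$$
If $L \ge 4\ell^2$, then $\tilde\gamma$ lies in $B'$, and by \eqref{compare} its length is at most $(1+3\ell^2\rho)(1+\eta)h/s \le (1+\eta)\mu$. Letting $\eta \to 0$ shows that its endpoint $\tilde u = u + (z'-z)/s$ lies in $B_r(y)$. Hence so does $z' = s\tilde u + (1-s)v$. That is, $d(z,y) + h \le r$.
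\end{proof}

By (a), balls are closed and bounded in $X$. Being convex, they are weakly compact when $X$ is reflexive.

\subsection{Ultrafilters and dentability}

Let $\beta I$ be the compact space of ultrafilters on a set $I$. A statement holds for \emph{$\cU$-almost all} $i$ if it holds on a set belonging to $\cU \in \beta I$. A function from $I$ into a compact Hausdorff space has a limit along each $\cU$, and the limit is continuous in $\cU$. Ultrafilter limits of vectors will always be taken in the weak topology. A set belongs to the product ultrafilter $\cU \otimes \cV$ if, for $\cU$-almost all $i$, it contains $(i,k)$ for $\cV$-almost all $k$. Thus $\lim_{\cU \otimes \cV} = \lim_{\cU} \lim_{\cV}$.

Reflexive spaces have the Radon-Nikod\'ym property, so their bounded subsets are dentable \cite[Chapters III and V]{DiUh77}. This means the following.

\begin{proposition} \label{prop:dent}
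Let $T$ be a nonempty bounded subset of a reflexive Banach space and let $c > 0$. Then some $v \in T$ is not in the closed convex hull of $\{\xi \in T : \|\xi - v\| \ge c\}$.
\end{proposition}

\section{Existence of fixed points} \label{sec:Existence}

We can now state our main theorem.

\begin{theorem} \label{thm:main}
Let $d$ be an admissible metric on an open convex subset $\Omega$ of a reflexive Banach space $X$. If $K \subseteq \Omega$ is nonempty, closed, convex, and $d$-bounded, then every $d$-nonexpansive map $f: K \to K$ has a fixed point.
\end{theorem}

\begin{corollary} \label{cor:orbits}
Let $(\Omega,d)$ be as in Theorem \ref{thm:main}. In particular, it may be any of the Thompson, Hilbert, or Kobayashi geometries of Proposition \ref{prop:examples} in a reflexive space. For a $d$-nonexpansive map $f: \Omega \to \Omega$, the following are equivalent.
\begin{enumerate}[(a)]
\item $f$ has a fixed point.
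\item Some orbit of $f$ is $d$-bounded.
\item There is a $d$-bounded sequence $y_n$ with $d(y_n,f(y_n)) \to 0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (a) implies (b) and (c). Let $y_n$ be the orbit in (b) or the sequence in (c). For large $r$, the set $\{x \in \Omega : \limsup_n d(x,y_n) \le r\}$ is nonempty, closed, convex, $d$-bounded, and invariant under $f$. Apply Theorem \ref{thm:main}.
\end{proof}

Here is the plan of the proof. If $f$ has no fixed point, we construct a bounded set of difference quotients that is not dentable. Each quotient records the effect of moving an approximate fixed point. When the move is an average of other moves, we carry these out one at a time, which writes the quotient as a convex combination of new quotients. The new quotients turn out to be far from the old one.

For a norm, moving the terms of an average one at a time costs no extra length. In our geometries it does. For example, in the standard cone of $\R^n$ the points $y_i = \mathbf{1} + (e^D-1)e_i$ have Thompson distance $D$ from $\mathbf{1}$. Going from $\mathbf{1}$ to their mean one term at a time covers a distance that tends to $e^D - 1$ as $n \to \infty$. A fixed loss at every stage would make the quotients unbounded. We therefore use moves of size proportional to $2^{-j}$ at stage $j$, so that the losses have a convergent product. Each move must then be assembled from moves of half its size, with no first stage to build on. Lemma \ref{lem:scheme} solves this infinite recursion by compactness.

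\subsection{Minimal sets and resolvents}

For the rest of this section we suppose that $f: K \to K$ is a counterexample to Theorem \ref{thm:main}. Since $K$ is weakly compact, Zorn's lemma lets us assume that it has no proper, nonempty, closed, convex, invariant subset. Then $K$ is the closed convex hull of $f(K)$. It is also separable, since every point lies in a separable closed convex invariant set. Let $D > 0$ be the $d$-diameter of $K$. Let $L$ be the constant of Lemma \ref{lem:estimates} for a ball that contains every point within $d$-distance $1$ of $K$. For $x \in K$ write
$$\Delta(x) = d(x,f(x)).$$

The first lemma is the Goebel-Karlovitz lemma (see \cite{GoKi90}), whose proof needs only weakly closed convex balls.

\begin{lemma} \label{lem:GK}
If $x, y_n \in K$ and $\Delta(y_n) \to 0$, then $d(x,y_n) \to D$.
\end{lemma}

\begin{proof}
If not, we may assume that $d(x,y_n) \le r < D$ for all $n$ and that $y_n$ converges weakly to $w$. The set $\{u \in K : \limsup_n d(u,y_n) \le r\}$ is nonempty, closed, convex, and invariant, so it equals $K$. Balls are weakly closed, so $K \subseteq B_r(w)$. Thus $\{v \in K : K \subseteq B_r(v)\}$ is nonempty, closed, and convex. It is invariant because $K$ is the closed convex hull of $f(K)$. So it equals $K$, and $D \le r$, a contradiction.
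\end{proof}

For $a \in K$ and $0 < \epsilon < 1$, the map $y \mapsto \epsilon a + (1-\epsilon)f(y)$ is a strict contraction of $K$ by Lemma \ref{lem:estimates}(b). Let $R_\epsilon a$ be its fixed point. It depends continuously on $(\epsilon,a)$.

\begin{lemma} \label{lem:resolvent}
Let $a, a', q \in K$ and $0 < \epsilon < 1$, and put $y = R_\epsilon a$ and $y' = R_\epsilon a'$.
\begin{enumerate}[(a)]
\item $\Delta(y) \le L^2 D \epsilon$.
\item Both $d(y,q)$ and $d(f(y),q)$ are at most $d(a,q) + \epsilon^{-1}e^{LD}\Delta(q)$.
\item If $\{a,a',f(y),f(y')\}$ has $d$-diameter at most $\rho \le 1/(2L)$, then $d(y,y') \le e^{3L\rho} d(a,a')$.
\item If $\epsilon \le 1/2$, there is a compact interval $J_\epsilon \subset (0,1) \cap (0,2L^2\epsilon]$, depending only on $\epsilon$ and $L$, such that for each $x \in K$ some $\epsilon' \in J_\epsilon$ satisfies $d(y, R_{\epsilon'}x) \le d(a,x)$.
\end{enumerate}
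\end{lemma}

\begin{proof}
(a) This follows from $y - f(y) = \epsilon(a - f(y))$.

(b) Both distances are at most $r = d(y,q) + \Delta(q)$. If $r \le d(a,q)$ we are done. Otherwise Lemma \ref{lem:estimates}(d) gives $\Delta(q) = r - d(y,q) \ge \epsilon e^{-LD}(r - d(a,q))$.

(c) By Lemma \ref{lem:estimates}(c) and the nonexpansiveness of $f$,
$$d(y,y') \le \epsilon(1+L\rho)\,d(a,a') + (1 - \epsilon + L\epsilon\rho)\, d(y,y').$$
Rearrange, and use $(1+L\rho)/(1-L\rho) \le e^{3L\rho}$.

(d) Write $\omega(\epsilon) = \epsilon/(1-\epsilon)$ and let $J_\epsilon = \{\epsilon' : L^{-2} \le \omega(\epsilon')/\omega(\epsilon) \le L^2\}$. By the intermediate value theorem there is $\epsilon' \in J_\epsilon$ such that $z = R_{\epsilon'}x$ satisfies
$$\frac{\omega(\epsilon')}{\omega(\epsilon)} = \frac{\alpha(a,x)}{\alpha(f(y),f(z))}.$$
Apply (A4) to the pairs $(a,x)$ and $(f(y),f(z))$ with weights $\epsilon$ and $1-\epsilon$. Its left side is $d(y,z)$. If $d(f(y),f(z)) > d(a,x)$, then the strict inequality in (A4) gives $d(y,z) < d(f(y),f(z))$, which is impossible. So the maximum in (A4) is $d(a,x)$.
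\end{proof}

\subsection{Steps and their averages}

Put
$$\delta_j = 2^{-j}\min\{D, (64L)^{-1}\} \quad (j \ge 0), \qquad \kappa = (2L^3D)^{-1}.$$
A \emph{step of order $j$} is a map $W: K \to K$ with the following two properties.
\begin{itemize}
\item[S1.] There are $\delta < \delta_j$ and $\eta > 0$ such that $d(Wp,p) \le \delta$ whenever $\Delta(p) \le \eta$.
\item[S2.] For each nonempty norm compact $Q \subseteq K$ there is a nonempty norm compact $Q' \subseteq K$ such that $d(Wp,Q') \le e^{-\kappa\delta_j} d(p,Q)$ for all $p \in K$.
\end{itemize}
Let $\cW_j$ be the set of steps of order $j$, and let $\Delta(W) = \sup_{p \in K} \Delta(Wp)$.

\begin{lemma} \label{lem:steps}
\begin{enumerate}[(a)]
\item $\cW_j$ is nonempty and convex.
\item If $W \in \cW_j$ and $0<\epsilon \le 1/2$, then $R_\epsilon W \in \cW_j$ and $\Delta(R_\epsilon W) \le L^2D\epsilon$.
\item For each $W'' \in \cW_{j+1}$ there is $\eta > 0$ such that $W''W' \in \cW_j$ for all $W' \in \cW_{j+1}$ with $\Delta(W') \le \eta$.
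\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $x \in K$ and let $s = \delta_j/(2L^2D)$. The map $p \mapsto sx + (1-s)p$ moves points by at most $\delta_j/2$. By Lemma \ref{lem:estimates}(b) its Lipschitz constant is at most $1 - \kappa\delta_j$, so it is a step. A convex combination of steps $W_1, \ldots, W_n$ satisfies (S1) because balls are convex. If $Q_i'$ is the set given by (S2) for $W_i$, then by (A4) the combination satisfies (S2) with the compact set
$$Q' = \Big\{ \sum \lambda_i y_i : y_i \in Q_i', \ \lambda_i \ge 0, \ \sum \lambda_i = 1 \Big\}.$$

(b) Property (S1) follows from Lemma \ref{lem:resolvent}(b) with $q = p$. Property (S2) holds with the compact set $\{R_{\epsilon'}x : \epsilon' \in J_\epsilon, \, x \in Q'\}$ by Lemma \ref{lem:resolvent}(d). The bound is Lemma \ref{lem:resolvent}(a).

(c) Take the number $\eta$ given by (S1) for $W''$, and use $2\delta_{j+1} = \delta_j$.
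\end{proof}

An ultrafilter $\cP$ on $K$ is \emph{fine} if $\lim_{p \to \cP} \Delta(p) = 0$. Such ultrafilters exist by Lemma \ref{lem:resolvent}(a). Similarly, $\tau \in \beta\cW_j$ is \emph{fine} if $\lim_{W \to \tau}\Delta(W) = 0$.

Let $\cU \in \beta\cW_j$. A \emph{rule} for $\cU$ is a function $\Gamma$ that assigns a set in $\cU$ to each finite, possibly empty, sequence in $\cW_j$. A sequence $W_1, W_2, \ldots$ \emph{obeys} $\Gamma$ if $W_i \in \Gamma(W_1,\ldots,W_{i-1})$ for every $i$. Given a fine ultrafilter $\cP$ on $K$, we call $\sigma \in \beta\cW_j$ an \emph{average of $\cU$ over $\cP$} if it satisfies these two conditions.
\begin{itemize}
\item[M1.] For each rule $\Gamma$ for $\cU$, $\sigma$-almost every $V$ is a finite convex combination of the terms of some sequence that obeys $\Gamma$.
\item[M2.] There is $x \in K$ with $\lim_{V \to \sigma} \lim_{p \to \cP} d(Vp,x) \le e^{-\kappa\delta_j}D$.
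\end{itemize}

\begin{lemma} \label{lem:average}
Every $\cU \in \beta\cW_j$ has an average over every fine $\cP$.
\end{lemma}

\begin{proof}
Let $r = e^{-\kappa\delta_j}D$ and $W \in \cW_j$. Apply (S2) with $Q$ a single point. Since $Q'$ is norm compact, there is $x_W \in Q'$ with $\lim_{\cP} d(Wp,x_W) \le r$. Let $\alpha_W = \lim_{\cP} \alpha(Wp,x_W) \in [L^{-1},L]$, and let $x$ be the weak limit of $x_W$ along $\cU$.

For a rule $\Gamma$ and $\eta > 0$, let $E(\Gamma,\eta)$ be the set of all $V$ that are finite convex combinations of the terms of a sequence obeying $\Gamma$ and that satisfy $\lim_{\cP} d(Vp,x) \le r + \eta$. We claim that this set is not empty. The weak topology on the separable, weakly compact set $K$ is metrizable. So we can choose inductively a sequence $W_i$ that obeys $\Gamma$ and has $x_{W_i} \to x$ weakly. Then $\alpha_{W_i}(x_{W_i} - x) \to 0$ weakly. By Mazur's theorem, there are finitely many weights $s_i \ge 0$ with sum $1$ and $\|\sum s_i\alpha_{W_i}(x_{W_i} - x)\| \le \eta/L^2$. Put
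$$V = \sum s_iW_i, \qquad x' = \frac{\sum s_i\alpha_{W_i}x_{W_i}}{\sum s_i\alpha_{W_i}}.$$
Then $d(x',x) \le \eta$. Applying (A4) to the pairs $(W_ip,x_{W_i})$ and passing to the limit gives $\lim_{\cP} d(Vp,x') \le r$. So $V \in E(\Gamma,\eta)$.

The pointwise intersection of two rules is a rule. Hence the sets $E(\Gamma,\eta)$ have the finite intersection property. Any ultrafilter on $\cW_j$ that contains them all is an average.
\end{proof}

We use three operations on ultrafilters.
\begin{itemize}
\item For $\sigma \in \beta\cW_j$ and $0<\epsilon \le 1/2$, let $R_\epsilon\sigma \in \beta\cW_j$ be the image of $\sigma$ under $V \mapsto R_\epsilon V$.
\item For fine $\tau$ and $\cP$, let $\tau\cP$ be the image of $\tau \otimes \cP$ under $(W,p) \mapsto Wp$. It is a fine ultrafilter on $K$.
\item For fine $\tau',\tau'' \in \beta\cW_{j+1}$, let $\tau''\tau'$ be the image of $\tau'' \otimes \tau'$ under $(W'',W') \mapsto W''W'$. By Lemma \ref{lem:steps}(c), it is an ultrafilter on $\cW_j$.
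\end{itemize}

A \emph{scheme} $\cS$ assigns to each $j \ge 0$ and each fine $\cP$ a nonempty closed set $\cS_j(\cP) \subseteq \beta\cW_j$ of fine ultrafilters. Given a scheme, let $\cA_j(\cP)$ be the set of all averages over $\cP$ of the ultrafilters
\begin{equation} \label{twostep}
\tau''\tau', \quad \text{where } \tau' \in \cS_{j+1}(\cP) \text{ and } \tau'' \in \cS_{j+1}(\tau'\cP).
\end{equation}
It is nonempty by Lemma \ref{lem:average}.

\begin{lemma} \label{lem:scheme}
There is a scheme such that, for all $j$ and $\cP$,
\begin{equation} \label{stable}
\cS_j(\cP) = \bigcap_{0 < \epsilon_0 \le 1/2} \overline{\{ R_\epsilon\sigma : 0 < \epsilon \le \epsilon_0, \ \sigma \in \cA_j(\cP) \}}.
\end{equation}
\end{lemma}

\begin{proof}
For any scheme $\cS$, the right side of \eqref{stable} is a decreasing intersection of nonempty compact sets. Its elements are fine by Lemma \ref{lem:steps}(b). So it defines a scheme $\Phi(\cS)$. Order schemes by pointwise inclusion. Then $\Phi$ is order-preserving.

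By Lemma \ref{lem:steps}, fine ultrafilters on $\cW_j$ exist, and they form a closed set. So there is a largest scheme, and it satisfies $\Phi(\cS) \subseteq \cS$. The intersection of a chain of schemes with this property is a scheme, by compactness, and has the same property. Zorn's lemma gives a minimal such $\cS$. Since $\Phi(\Phi(\cS)) \subseteq \Phi(\cS) \subseteq \cS$, minimality forces $\Phi(\cS) = \cS$.
\end{proof}

From now on, $\cS$ and $\cA$ refer to a fixed scheme that satisfies \eqref{stable}.

\subsection{Difference quotients}

Let $A_0 = 1$ and $A_{j+1} = e^{16L\delta_j}A_j$. Then $1 \le A_j \le e^{32L\delta_0} < 2$ for all $j$.

A \emph{frame of order $j$} is a pair $F = (\cD,t)$, where $0 < t \le 1$ and $\cD$ is an ultrafilter on the set of pairs $(p,G)$ with $p \in K$ and $G: K \to K$. We require that the image $\cP_F$ of $\cD$ under $(p,G) \mapsto p$ be fine. We also require a constant $N \ge 0$ such that $\cD$-almost every $(p,G)$ satisfies
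\begin{align}
d(Gu,Gu') &\le A_j t \, d(u,u'), \label{F1} \\
D - d(Gu,q) &\ge A_j^{-1} t \, (D - d(u,q)) - N\Delta(q), \label{F2}
\end{align}
for all $u,u' \in K \cap B_{2\delta_j}(p)$ and all $q \in K$. Every fine $\cP$ gives a frame of order $0$ with $G = \id$, $t = 1$, and $N = 0$.

For a frame $F$ of order $j$ and any $\tau \in \beta\cW_j$, define
\begin{equation} \label{quotient}
\xi(F,\tau) = \frac{1}{t\delta_j} \lim_{W \to \tau} \, \lim_{(p,G) \to \cD} \big( G(Wp) - G(p) \big).
\end{equation}
By (S1) and \eqref{F1}, we have $\|\xi(F,\tau)\| \le 2L$. This vector is a positive multiple of a difference of two points of $K$, and it is weakly continuous in $\tau$.

\begin{lemma} \label{lem:frame}
Let $(\cD,t)$ be a frame of order $j$, let $0 < \epsilon < 1$, and let $0 < s \le 1$. For $\cD$-almost every $(p,G)$, and for every $b \in K \cap B_{\delta_j}(p)$, the map
$$H(u) = G R_\epsilon(su + (1-s)b)$$
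satisfies \eqref{F1} and \eqref{F2} on $K \cap B_{3\delta_j/2}(p)$, with $A_{j+1}$, $st$, and $N + \epsilon^{-1}e^{LD}$ in place of $A_j$, $t$, and $N$.
\end{lemma}

\begin{proof}
For almost every $(p,G)$ we have $\epsilon^{-1}e^{LD}\Delta(p) \le \delta_j/2$. If $u \in K \cap B_{3\delta_j/2}(p)$, then $a = su + (1-s)b$ lies in the same ball. By Lemma \ref{lem:resolvent}(b), the points $R_\epsilon a$ and $f(R_\epsilon a)$ lie in $B_{2\delta_j}(p)$. Thus Lemmas \ref{lem:estimates}(c) and \ref{lem:resolvent}(c) apply with $\rho = 4\delta_j$, and
$$d(Hu,Hu') \le A_j t \cdot e^{12L\delta_j} \cdot s(1+4L\delta_j)\, d(u,u') \le A_{j+1} st \, d(u,u').$$
By Lemmas \ref{lem:resolvent}(b) and \ref{lem:estimates}(d),
\begin{align*}
D - d(R_\epsilon a,q) &\ge D - d(a,q) - \epsilon^{-1}e^{LD}\Delta(q) \\
&\ge se^{-4L\delta_j}(D - d(u,q)) - \epsilon^{-1}e^{LD}\Delta(q).
\end{align*}
Combine this with \eqref{F2} for $G$ at $R_\epsilon a$, noting that $A_j^{-1}t \le 1$.
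\end{proof}

The next lemma splits a quotient of order $j$ into quotients of order $j+1$.

\begin{lemma} \label{lem:split}
Let $F$ be a frame of order $j$, let $0<\epsilon \le 1/2$, and let $\sigma \in \cA_j(\cP_F)$. Then $\xi(F,R_\epsilon\sigma)$ is in the closed convex hull of
$$Z = \{ \xi(F',\tau) : F' \text{ is a frame of order } j+1, \ \tau \in \cS_{j+1}(\cP_{F'}) \}.$$
\end{lemma}

\begin{proof}
Write $F = (\cD,t)$ and $\cP = \cP_F$. Then $\sigma$ is an average of some $\cU = \tau''\tau'$ as in \eqref{twostep}. Suppose that $\phi \in X^*$ and $\phi \le \mu$ on $Z$. By the Hahn-Banach theorem, it suffices to show that $\phi(\xi(F,R_\epsilon\sigma)) \le \mu$.

Let $S_i = \{s \in [0,1]^i : s_1 + \cdots + s_i \le 1\}$. For $s \in S_i$ and $W_1,\ldots,W_i \in \cW_j$, put
$$h_i(s;W_1,\ldots,W_i) = \lim_{(p,G) \to \cD} \phi\Big( GR_\epsilon\Big( p + \sum_{k \le i} s_k(W_kp - p) \Big) \Big).$$
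By Lemma \ref{lem:resolvent}(b), $d(R_\epsilon p,p) \to 0$ along $\cP$. So \eqref{F1} gives $h_0 = \lim_{\cD}\phi(Gp)$.

Fix $W_1,\ldots,W_{i-1}$. For $s \in S_i$ and $W \in \cW_j$, let
$$g(s,W) = h_i(s;W_1,\ldots,W_{i-1},W) - h_{i-1}((s_1,\ldots,s_{i-1});W_1,\ldots,W_{i-1}).$$
We claim that
\begin{equation} \label{increment}
\lim_{W \to \cU} g(s,W) \le s_i t \delta_j \mu.
\end{equation}
This is trivial if $s_i = 0$, so let $s_i > 0$. To each $(p,G)$ associate the map
$$H(u) = GR_\epsilon\Big( p + \sum_{k < i} s_k(W_kp - p) + s_i(u - p) \Big).$$
The argument of $R_\epsilon$ equals $s_iu + (1-s_i)b$, where $b$ is a convex combination of $p, W_1p, \ldots, W_{i-1}p$. By (S1), $b \in B_{\delta_j}(p)$ for almost every $(p,G)$. So Lemma \ref{lem:frame} applies to $H$.

Let $\cD'$ be the image of $\cD$ under $(p,G) \mapsto (p,H)$. Let $\cD''$ be the image of $\tau' \otimes \cD$ under $(W',(p,G)) \mapsto (W'p,H)$. For each $W' \in \cW_{j+1}$ and almost every $p$, the balls of radius $2\delta_{j+1}$ about $p$ and about $W'p$ are contained in $B_{3\delta_j/2}(p)$. Therefore $F' = (\cD',s_it)$ and $F'' = (\cD'',s_it)$ are frames of order $j+1$, with $\cP_{F'} = \cP$ and $\cP_{F''} = \tau'\cP$. In the identity
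$$H(W''W'p) - H(p) = \big(H(W'p) - H(p)\big) + \big(H(W''W'p) - H(W'p)\big),$$
take limits along $\cD$, then along $\tau'$, and then along $\tau''$. The result is
$$\lim_{W \to \cU} g(s,W) = s_it\delta_{j+1}\big( \phi(\xi(F',\tau')) + \phi(\xi(F'',\tau'')) \big).$$
Both quotients belong to $Z$, and this proves \eqref{increment}.

By Lemma \ref{lem:frame} with $s = 1$, almost every map $GR_\epsilon$ is $2$-Lipschitz for $d$ on $K \cap B_{\delta_j}(p)$. Hence $g(s,W)$ is Lipschitz in $s$, with a constant that does not depend on $W$. Since $S_i$ is compact, the limit in \eqref{increment} is uniform in $s$. So for each $\eta > 0$, the set
$$\Gamma(W_1,\ldots,W_{i-1}) = \{ W : g(s,W) \le s_it\delta_j\mu + 2^{-i}\eta \text{ for all } s \in S_i \}$$
belongs to $\cU$. These sets define a rule $\Gamma$.

Let $V = \sum_{i \le n} s_iW_i$ be a convex combination of the terms of a sequence that obeys $\Gamma$. Summing the increments gives
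$$\lim_{\cD} \phi\big( G(R_\epsilon Vp) - G(p) \big) = h_n(s;W_1,\ldots,W_n) - h_0 \le t\delta_j\mu + \eta.$$
By (M1), this holds for $\sigma$-almost every $V$. Since $\eta$ is arbitrary, $\phi(\xi(F,R_\epsilon\sigma)) \le \mu$.
\end{proof}

The last lemma shows that quotients formed with small $\epsilon$ avoid any given quotient. The constant $c$ does not depend on the frame or its order.

\begin{lemma} \label{lem:far}
Let $c = 1/(32L^4)$. Let $F$ be a frame of order $j$, and let $v = \lambda(a-b)$ with $\lambda > 0$ and $a,b \in K$. There is $0<\epsilon_0 \le 1/2$ such that
$$\|\xi(F,R_\epsilon\sigma) - v\| \ge c \quad \text{for all } 0<\epsilon \le \epsilon_0 \text{ and } \sigma \in \cA_j(\cP_F).$$
\end{lemma}

\begin{proof}
Write $F = (\cD,t)$, and put
$$w = \lim_{\cD} G(p), \qquad y = w + t\delta_jv, \qquad \theta = \frac{1}{1 + t\delta_j\lambda}, \qquad \nu = \frac{t\delta_j}{32L^3}.$$
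The point $y$ need not lie in $K$, but
$$y_0 = \theta y + (1-\theta)b = \theta w + (1-\theta)a$$
does. None of these objects depends on $\epsilon$ or $\sigma$. By Lemma \ref{lem:GK}, we can choose $0<\epsilon_0 \le 1/2$ so that every $q \in K$ with $\Delta(q) \le 2L^4D\epsilon_0$ satisfies
\begin{equation} \label{choice}
N\Delta(q) \le \nu \quad \text{and} \quad D - d(y_0,q) < 2\nu\theta e^{-L(D+1)}.
\end{equation}

Let $\epsilon \le \epsilon_0$ and $\sigma \in \cA_j(\cP_F)$, and let $x$ be the point given by (M2). By Lemma \ref{lem:resolvent}(d), for each $V$ and $p$ there is $\epsilon' \in J_\epsilon$ with $d(R_\epsilon Vp, R_{\epsilon'}x) \le d(Vp,x)$. Let $\epsilon^* \in J_\epsilon$ be the limit of $\epsilon'$ along $\sigma \otimes \cP_F$, and let $q = R_{\epsilon^*}x$. Then $\Delta(q) \le 2L^4D\epsilon_0$, so $q$ satisfies \eqref{choice}. Since $R_{\epsilon'}x$ is norm continuous in $\epsilon'$,
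$$\lim_{V \to \sigma} \lim_{p \to \cP_F} d(R_\epsilon Vp,q) \le e^{-\kappa\delta_j}D \le D - \tfrac12 \kappa\delta_jD = D - \frac{\delta_j}{4L^3}.$$
Now \eqref{F2} gives
$$\lim_{V \to \sigma} \lim_{\cD} d(G(R_\epsilon Vp),q) \le D - 4\nu + N\Delta(q) \le D - 3\nu.$$
The iterated weak limit of $G(R_\epsilon Vp)$ is the point $w' = w + t\delta_j\xi(F,R_\epsilon\sigma)$ of $K$. Balls are weakly closed, so $d(w',q) \le D - 3\nu$.

Suppose that $\|\xi(F,R_\epsilon\sigma) - v\| < c$. Then $\|y - w'\| < \nu/L$. By Lemma \ref{lem:estimates}(a), $y \in \Omega$ and $d(y,w') \le \nu \le 1$. Thus $d(y,q) \le D - 2\nu$ and $d(y,b) \le D+1$. Lemma \ref{lem:estimates}(d), with $r = D$, gives
$$D - d(y_0,q) \ge \theta e^{-L(D+1)} (D - d(y,q)) \ge 2\nu\theta e^{-L(D+1)}.$$
This contradicts \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be the set of all vectors $\xi(F,R_\epsilon\sigma)$, where $F$ is a frame of any order $j$, $0 < \epsilon \le 1/2$, and $\sigma \in \cA_j(\cP_F)$. It is nonempty and bounded by $2L$. Fix $v \in T$, and let $T_v = \{\xi \in T : \|\xi - v\| \ge c\}$ with $c$ as in Lemma \ref{lem:far}.

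Let $F'$ be a frame of any order $k$, and let $\tau \in \cS_k(\cP_{F'})$. By Lemma \ref{lem:far}, there is $\epsilon_0$ such that $\xi(F',R_\epsilon\sigma) \in T_v$ for all $\epsilon \le \epsilon_0$ and $\sigma \in \cA_k(\cP_{F'})$. By \eqref{stable}, $\tau$ is in the closure of the set of these ultrafilters $R_\epsilon\sigma$. So $\xi(F',\tau)$ is in the weak closure of $T_v$, and hence in its closed convex hull.

By Lemma \ref{lem:split}, $v$ is in the closed convex hull of such vectors $\xi(F',\tau)$. Therefore every $v \in T$ lies in the closed convex hull of $T_v$. This contradicts Proposition \ref{prop:dent}, so $f$ has a fixed point.
\end{proof}

\section{Fixed point sets in Thompson's metric} \label{sec:Sets}

Theorem \ref{thm:main} puts a fixed point in every nonempty, closed, convex, $d_T$-bounded invariant set. This is what is needed for Bruck's method \cite{Bruck73} of constructing retractions. Versions of the next result with compactness assumptions are in \cite[Theorem 4.7]{Nussbaum88} and \cite[Corollary 3.2]{Lins23}.

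\begin{theorem} \label{thm:retract}
Let $C$ be a normal, closed cone with nonempty interior in a reflexive Banach space. If $f: \inter{C} \to \inter{C}$ is $d_T$-nonexpansive and has a $d_T$-bounded orbit, then there is a $d_T$-nonexpansive retraction of $\inter{C}$ onto $\Fix(f)$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:orbits}, $f$ has a fixed point $u$. Let $\mathcal{N}$ be the set of $d_T$-nonexpansive self-maps of $\inter{C}$ that fix each point of $\Fix(f)$. Each $g \in \mathcal{N}$ sends $x$ into the weakly compact ball of radius $d_T(x,u)$ about $u$. The sets $\{(x,y) : e^{-r}x \le y \le e^rx\}$ are closed and convex. So $\mathcal{N}$ is convex, and by Tychonoff's theorem it is compact for pointwise weak convergence.

By Zorn's lemma, there is a minimal nonempty closed convex set $\mathcal{I} \subseteq \mathcal{N}$ such that $f \circ g \in \mathcal{I}$ for all $g \in \mathcal{I}$. Fix $x \in \inter{C}$. The set $\{g(x) : g \in \mathcal{I}\}$ is closed, convex, $d_T$-bounded, and invariant under $f$, so it contains some $y \in \Fix(f)$. By minimality, $\{g \in \mathcal{I} : g(x) = y\}$ is all of $\mathcal{I}$. As $x$ was arbitrary, each $g \in \mathcal{I}$ maps $\inter{C}$ into $\Fix(f)$ and is a retraction.
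\end{proof}

The next theorem was proved in finite dimensions in \cite[Theorem 5.2]{Lins23}, using the topology of real analytic varieties. We instead continue an extremal identity analytically, as Lins does for norms in \cite[Theorem 5.3]{Lins22}.

\begin{theorem} \label{thm:analytic}
Let $C$ be a normal, closed cone with nonempty interior in a reflexive Banach space. If $f: \inter{C} \to \inter{C}$ is real analytic and $d_T$-nonexpansive, then $\Fix(f)$ is empty, a single point, or $d_T$-unbounded.
\end{theorem}

\begin{proof}
Let $u$ and $v$ be fixed points with $r = d_T(u,v) > 0$. Exchanging them if necessary, we may assume that $M = M(v/u)$ equals $e^r$. Then $m = m(v/u) \ge e^{-r}$. Since $Mu - v \in \partial C$, there is a nonzero $\phi \in X^*$, nonnegative on $C$, with $\phi(v) = e^r\phi(u) > 0$.

Put $a = (v - mu)/(M-m)$ if $m < M$, and $a = u$ otherwise. Then $a$ and $b = u - a$ lie in $C$. The curve $z(t) = M^ta + m^tb$, $t \in \R$, is real analytic and lies in $\inter{C}$. It satisfies $z(0) = u$, $z(1) = v$, and $d_T(z(t),z(t')) \le r|t-t'|$.

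Let $\mathcal{G}$ be the set of real analytic, $d_T$-nonexpansive self-maps of $\inter{C}$ that fix $u$ and $v$. It is convex by (A4), and it is closed under composition. For $g \in \mathcal{G}$ and $0 \le t \le 1$, we have $e^{-r(1-t)}v \le g(z(t)) \le e^{rt}u$. Hence
$$\phi(g(z(t))) = e^{rt}\phi(u).$$
By analyticity this holds for all $t$. Fix $t > 0$. The closure of $\{g(z(t)) : g \in \mathcal{G}\}$ is convex, invariant under $f$, and contained in $B_{rt}(u)$. By Theorem \ref{thm:main} it contains a fixed point $y$. Since $\phi(y) = e^{rt}\phi(u)$, we have $d_T(y,u) \ge rt$. So $\Fix(f)$ is unbounded.
\end{proof}

\section{Application to nonlinear eigenvector problems} \label{sec:Eigen}

A map $f: \inter{C} \to \inter{C}$ is \emph{order-preserving} if $x \le y$ implies $f(x) \le f(y)$, and \emph{homogeneous} if $f(tx) = tf(x)$ for all $t > 0$. The following criteria go back, in finite dimensions, to Nussbaum \cite{Nussbaum88} and to Gaubert and Gunawardena \cite{GaGu04}.

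\begin{theorem} \label{thm:PF}
Let $C$ be a normal, closed cone with nonempty interior in a reflexive Banach space, and let $f: \inter{C} \to \inter{C}$ be order-preserving and homogeneous. Then $f$ has an eigenvector in $\inter{C}$ if and only if some orbit of $f$ is $d_H$-bounded. In particular, it has one if
$$\{x \in \inter{C} : m(f(x)/x) \ge \lambda \text{ and } M(f(x)/x) \le \mu\}$$
is nonempty and $d_H$-bounded for some $0 \le \lambda \le \mu \le \infty$.
\end{theorem}

\begin{proof}
Applying $f$ to $m(x/y)y \le x \le M(x/y)y$ shows that $f$ is $d_H$-nonexpansive. So $x \mapsto f(x)/\psi(f(x))$ is a $d_H$-nonexpansive self-map of a section $\Sigma$. Its fixed points are the eigenvectors of $f$ in $\Sigma$, and Corollary \ref{cor:orbits} applies. The last statement follows because the displayed set is invariant under $f$.
\end{proof}

We finish by showing that reflexivity is the right hypothesis. The example is an adaptation to cones of the operators of Fonf, Lin, and Wojtaszczyk \cite{FLW01}, which are power bounded but not mean ergodic.

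\begin{theorem} \label{thm:converse}
For a real Banach space $X$, the following are equivalent. In (b) and (c), $C$ ranges over the normal, closed cones with nonempty interior in closed subspaces of $X$.
\begin{enumerate}[(a)]
\item $X$ is reflexive.
\item Every $d_T$-nonexpansive self-map of $\inter{C}$ with a $d_T$-bounded orbit has a fixed point.
\item Every order-preserving homogeneous self-map of $\inter{C}$ with a $d_H$-bounded orbit has an eigenvector in $\inter{C}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Closed subspaces of reflexive spaces are reflexive, so (a) implies (b) and (c) by Corollary \ref{cor:orbits} and Theorem \ref{thm:PF}.

Suppose that $X$ is not reflexive. By a theorem of Singer and Pe{\l}czy\'nski \cite{Pelczynski62,Singer62}, it contains a basic sequence $e_k$ with $\inf_k\|e_k\| > 0$ and $\sup_n\|e_1 + \cdots + e_n\| < \infty$. Let $Y$ be its closed span. For $y = \sum_k y_ke_k \in Y$, put
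$$E_ny = y_1(e_1 + \cdots + e_n) + \sum_{k > n} y_ke_k.$$
These operators are uniformly bounded, $E_1 = \id$, and $E_mE_n = E_{\max\{m,n\}}$. So $|y| = \sup_n\|E_ny\|$ is an equivalent norm on $Y$, and $|E_ny| \le |y|$ for all $n$. Choose $\rho > |e_1|$. Then $C = \{y \in Y : |y| \le \rho y_1\}$ is a normal, closed cone with interior $\{y : |y| < \rho y_1\}$.

The linear map $f = \sum_{n \ge 1} 2^{-n}E_n$ preserves $y_1$ and does not increase $|y|$. So it preserves $C$ and $\inter{C}$, and it is nonexpansive in both metrics. The orbit of $e_1$ lies in $\{y : y_1 = 1, \, |y| \le |e_1|\}$. This set is norm bounded and has positive distance from $Y \setminus C$, so it is bounded in both metrics.

An eigenvector $y \in \inter{C}$ would have $y_1 > 0$, so its eigenvalue would be $1$. The $k$-th coordinate of $f(y)$ is $2^{1-k}y_1 + (1 - 2^{1-k})y_k$, so $y_k = y_1$ for all $k$. This is impossible, because $y_ke_k \to 0$. Thus (b) and (c) both fail.
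\end{proof}

\begin{remark}
The assumption that $C$ has interior in a reflexive space is a real restriction. Any nonzero part of a normal cone is the interior of a cone for an order-unit norm (see \cite[Section 2.1]{Lins23}), but that norm need not be reflexive. Our results therefore do not apply to arbitrary parts of cones in reflexive spaces.
\end{remark}

\end{document}
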